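\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\bp}{\mathbf p}\newcommand{\bz}{\mathbf z}\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}\newcommand{\bn}{\mathbf n}\newcommand{\bj}{\mathbf j}
\newcommand{\cF}{\mathcal F}\newcommand{\cT}{\mathcal T}\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}\newcommand{\cP}{\mathcal P}\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}\newcommand{\cD}{\mathcal D}\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}\newcommand{\CR}{\mathrm{CR}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

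\title{Connection probabilities of $N$ points for two-dimensional percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $N$, we compute the scaling limit of the probability that $N$ points of the plane lie in the same cluster of critical site percolation on the triangular lattice. It is an absolutely convergent sum over the multicurves of the $N$-punctured sphere. Each term is the analytic continuation of a contour integral of $c=0$ Virasoro conformal blocks against imaginary DOZZ constants. We also obtain the weight of every isotopy class of interfaces. The proof uses a discrete holomorphic observable with values in representations of the Kauffman bracket skein algebra. The convergence of the conformal block expansion, in every channel, is part of the result.
\end{abstract}

\section{Introduction}

Critical site percolation on the triangular lattice has a conformally invariant scaling limit \cite{Smi,CN}, described by $\mathrm{SLE}_6$ and the conformal loop ensemble $\mathrm{CLE}_6$. This has led to the exact values of its arm exponents, from the polychromatic ones \cite{SW} to the backbone exponent \cite{NQSZ} and the higher monochromatic ones \cite{Cai}. Physicists expect much more, namely that all correlation functions can be computed within a conformal field theory (CFT). Nolin, Qian, Sun and Zhuang end the introduction of \cite{NQSZ} with a question about this CFT, and point to the four-point formula proposed in \cite{HJS}.

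The basic correlation functions are the probabilities that $N$ given points are connected. Camia \cite{Cam} proved that they have M\"obius covariant scaling limits. For $N=3$ only a constant is then unknown. It was predicted by Delfino and Viti \cite{DV} and derived by Ang, Cai, Sun and Wu \cite{ACSW}. For $N=4$, a bootstrap formula for a large class of CLE correlation functions was obtained very recently in \cite{CB}. To our knowledge, no formula has been proved for any $N\ge5$. In this paper we treat all $N$.

\subsection{Main results on the connection probabilities}\label{sec:main}

Color the hexagons of mesh $\delta$ black or white, independently and with equal probability. Clusters may have either color, and \emph{interfaces} are the loops that separate them. Let $\pi_\delta^2$ be the probability that the points $0$ and $1$ lie in the same cluster. By \cite{Cam}, the limit
\[
P_N(\bz)=\lim_{\delta\to0}\pi_\delta^{-N}\,\P(z_1,\dots,z_N\text{ lie in the same cluster})
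\]
exists and is M\"obius covariant, with exponent $5/48$ at each point. Our formula for it has three ingredients.

\medskip\noindent\textbf{Structure constants.} Put
\[
\Delta(p)=\tfrac32p^2-\tfrac1{24},\qquad w(p)=2\cos(2\pi p),\qquad h=\Delta(\tfrac14)=\tfrac5{96}.
\]
Let $U(x)=\Upsilon_b(x/b)$, where $b=\sqrt{2/3}$ and $\Upsilon_b$ is Zamolodchikov's function. It is entire, with zeros in $\frac13\Z$. The imaginary DOZZ constant is
\begin{equation}\label{eq:dozz}
\widehat C(p_1,p_2,p_3)=\mathrm{const}\cdot
\frac{\prod_{\pm,\pm}U(\frac56+p_1\pm p_2\pm p_3)}{\prod_{i=1}^3\big(U(\frac23+2p_i)\,U(\frac23-2p_i)\big)^{1/2}},
\end{equation}
normalized so that $\widehat C(p,p,\frac16)=1$.

\medskip\noindent\textbf{Multicurves.} Let $N\ge4$, $d=N-3$ and $S=\widehat\C\setminus\{z_1,\dots,z_N\}$. A simple loop in $S$ is \emph{peripheral} if it has exactly one of the $z_i$ on one side, and \emph{essential} if it has at least two on each side. A \emph{multicurve} is an isotopy class of finitely many disjoint essential loops, possibly none. We write it as $\lambda=\prod\gamma^{k_\gamma}$, where $k_\gamma$ counts parallel copies. Covariant functions that depend on a multicurve are regarded as functions on the Teichm\"uller space $\cT$, the universal cover of the space of configurations $\bz$ with three points fixed.

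Every multicurve can be written as $\prod_e\gamma_e^{k_e}$ with $k_e\ge0$, where $(\gamma_e)$ is a \emph{pants decomposition}: a family of $d$ disjoint, non-isotopic essential loops. Its dual graph is a trivalent tree with leaves $z_i$ and internal edges $e$. Root it at $z_N=\infty$, and order the two descending edges $e',e''$ at each vertex $v$. Let $z(e)$ be the first leaf below $e$, and let $s_v=z(e'')-z(e')$. At the top vertex we take $z(e')=0$ and $z(e'')=1$. If an internal edge $e$ has upper end $e^+$, lower end $e^-$ and $m_e$ leaves below it, put
\[
q_e=s_{e^-}/s_{e^+}=e^{-t_e}.
\]
The $t_e$ with large real parts are coordinates on an open subset of $\cT$, which we call the \emph{cusp} of $(\gamma_e)$. There $\gamma_e$ is the core of a long round annulus, its \emph{neck}.

\medskip\noindent\textbf{Conformal blocks.} Give each internal edge a momentum $p_e\notin\frac16\Z$, and each leaf the momentum $\frac14$. The $c=0$ Verma modules of weights $\Delta(p_e)$ and $h$ are irreducible. Composing their chiral vertex operators along the tree gives the Virasoro block \cite{BPZ}, the formal series
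\[
\cF_\bp(q)=\prod_eq_e^{\Delta(p_e)-m_eh}\sum_{\bn\in\mathbb N^d}a_\bn(\bp)\,q^\bn,\qquad a_0=1.
\]
The coefficient $a_\bn$ is the rational function obtained by contracting the three-point forms at the vertices with the inverse Gram matrices at levels $n_e$. Let $D(\bp)$ be the product of \eqref{eq:dozz} over the $N-2$ vertices. Each internal square root occurs twice, so $D$ is holomorphic on $\cP=(\C\setminus\frac16\Z)^d$. For $\lambda=\prod_e\gamma_e^{k_e}$ define
\begin{equation}\label{eq:I}
\cI_\lambda=\int_{(\R+i)^d}e^{2\pi i\sum_ek_ep_e}\,D(\bp)\,\cF_\bp(q)\,\cF_\bp(\bar q)\,d\bp,
\end{equation}
where $q^a\bar q^{\,a}$ means $|q|^{2a}$.

\begin{theorem}\label{thm:main}
Let $N\ge4$. The integral \eqref{eq:I}, with its integrand expanded in powers of $q$ and $\bar q$, converges absolutely when all the $q_e$ are small. It extends to a real-analytic function on $\cT$, which depends on $\lambda$ but not on the pants decomposition. For all distinct $z_1,\dots,z_N$,
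\begin{equation}\label{eq:main}
P_N(\bz)=\sum_\lambda\ \Big(\prod_{\gamma:\,k_\gamma\ge1}2\cos\frac{\pi k_\gamma}2\Big)\,\cI_\lambda(\bz),
\end{equation}
where the sum runs over all multicurves and converges absolutely.
\end{theorem}

\subsection{The connection probabilities in terms of multicurves}

Theorem~\ref{thm:main} is one case of a formula for the topology of the interfaces. Let
\[
Z_\lambda=\lim_{\delta\to0}\pi_\delta^{-N}\,\P(\text{no interface is peripheral, and the essential ones form }\lambda).
\]
Thus $P_N=Z_\emptyset$. For $k\ge1$ define $T_k$ by $T_k(\zeta+\zeta^{-1})=\zeta^k+\zeta^{-k}$. Expanding $T_\lambda=\prod_{k_\gamma\ge1}T_{k_\gamma}(\gamma)$ gives a finite combination of multicurves. The $T_\lambda$ form the Chebyshev basis \cite{Thu}.

\begin{theorem}\label{thm:lam}
We have $\sum_\lambda Z_\lambda\,\lambda=\sum_\lambda\cI_\lambda\,T_\lambda$. The coefficient of each multicurve on the right is an absolutely convergent series.
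\end{theorem}

A multicurve determines how the points are split among clusters. So Theorem~\ref{thm:lam} gives the limiting probability of every partition without singletons. It also gives
\[
\cI_\emptyset=\sum_{\lambda:\ \text{all }k_\gamma\text{ even}}Z_\lambda\prod_\gamma\binom{k_\gamma}{k_\gamma/2}.
\]
The left side is the $N$-point function of $c\le1$ Liouville theory \cite{RS}, at $c=0$ and weights $h$. This function is therefore positive and crossing symmetric.

Both theorems follow from a bootstrap formula for a generating function. Fix a pants decomposition. In Section~\ref{sec:skein} we define weights $\ell_\bp(\lambda)$, rational in the $w(p_e)$, such that $\ell_\bp(\prod\gamma_e^{k_e})=\prod w(p_e)^{k_e}$. Put
\[
\Phi_\bp=\sum_\lambda Z_\lambda\,\ell_\bp(\lambda),\qquad\bp\in\cP .
\]

\begin{theorem}\label{thm:boot}
The function $\Phi_\bp$ extends holomorphically from the diagonal to $\cT\times\overline\cT$, with bounds that are locally uniform in $\bp\in\cP$. If all the $q_e$ are small, then
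\begin{equation}\label{eq:boot}
\Phi_\bp=\sum_{\bj\in\Z^d}D(\bp+\bj)\,\cF_{\bp+\bj}(q)\,\cF_{\bp+\bj}(\bar q)
\end{equation}
for $\bp\in([0,1]+i)^d$, and the expanded series converges absolutely and uniformly.
\end{theorem}

\subsection{Exact solvability via discrete holomorphicity}

We let interfaces end at extra points, called legs, and regard a configuration as a tangle. The three-term relation behind Khristoforov and Smirnov's proof of Cardy's formula \cite{KS} is then the Kauffman skein relation at $A=e^{i\pi/3}$. It follows that the expected tangle is holomorphic in the legs. This carries the $\mathrm{SLE}_6$ martingale equation from the boundary to the bulk, where it becomes a chiral BPZ equation (Section~\ref{sec:obs}).

With $d$ legs, these equations control the derivatives in all $d$ moduli. A Bernstein-type inequality then shows that the observable is a finite sum of holomorphic times antiholomorphic functions, which for real $\bp$ grow polynomially under Dehn twists (Section~\ref{sec:fact}). So $\Phi_\bp$ is the Laplace transform of a distribution. The monodromy of one leg forces this distribution to be a discrete sum of conformal blocks, and convergence follows. In Section~\ref{sec:boot} we carry this out, compute the coefficients from the three-point formula of \cite{ACSW}, and continue the result to complex $\bp$.

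\subsection{Outlook and perspectives}

\subsubsection{Related work}
\begin{itemize}
\item The closest works are \cite{CB,Full}. They split four-point functions according to the homotopy class of the separating loops, expand the loop weights in Fourier modes, and identify the zero mode with $c\le1$ Liouville theory. The form of the answer for $N=4$ is due to them. The proof in \cite{CB} uses the SLE loop CFT, a relation between blocks of central charges $c$ and $26-c$, and height models. We use none of these. Two-point functions in the disk are treated in \cite{JSW}. In physics, \cite{RJS} proposes discrete bootstrap expansions and indicates an extension to $N$ points.
\item Encoding the isotopy class of a loop ensemble by a holomorphic observable goes back to work on double dimers and $\mathrm{CLE}_4$; see \cite{Dub}. The action of loops on conformal blocks through the monodromy of a degenerate field is central to \cite{ILT}. Lemma~\ref{lem:const} was suggested by the constant term property of theta functions \cite{Man}.
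\end{itemize}

\subsubsection{Open questions}
\begin{itemize}
\item We prove convergence of \eqref{eq:I} in the cusp only, and use analytic continuation elsewhere. Can the continuation be done under the integral sign?
\item We expect Theorem~\ref{thm:lam} to hold in every genus and for every $\mathrm{CLE}_\kappa$. Is there a version for the backbone, whose connectivity is not a function of the isotopy class of the interfaces?
\end{itemize}

\section{Multicurves and the skein algebra}\label{sec:skein}

In this section we define $\ell_\bp$ and reduce Theorems~\ref{thm:main} and~\ref{thm:lam} to Theorem~\ref{thm:boot}. The pants decomposition $(\gamma_e)$ is fixed from now on. Constants may depend on $N$.

\subsection{A family of representations}

Consider tangles in $S\times[0,1]$ with an even number of ends $\bx$ on the top and an even number of ends $\by$ on the bottom. The ends are called \emph{legs}. Impose the Kauffman relations at $A=e^{i\pi/3}$, and set peripheral loops equal to $0$. A contractible loop has value $-A^2-A^{-2}=1$ and a kink has value $-A^3=1$, so framings play no role. Since $A+A^{-1}=1$, every link in a ball has value $1$. The multicurves form a basis of the algebra of tangles without legs, in which the product is stacking.

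Let three strands enter a small disk, numbered counterclockwise. Let $\alpha_k$ be the diagram in which strand $k$ ends at a top leg and the other two are joined. Slide the leg of $\alpha_1$ over the joined strands and resolve the crossing. For one of the two crossing conventions, which we adopt, this gives
\begin{equation}\label{eq:three}
\alpha_1+e^{2\pi i/3}\alpha_2+e^{4\pi i/3}\alpha_3=0.
\end{equation}
Bottom legs satisfy the conjugate relation. Now let $\mathsf M$ drag a top leg counterclockwise around a simple loop, and let $\gamma$ be a parallel loop just inside it, placed on top. Joining strands $2$ and $3$ along $\gamma$ turns \eqref{eq:three} into
\begin{equation}\label{eq:drag}
e^{i\pi/3}\,\mathsf M+e^{-i\pi/3}\,\mathsf M^{-1}=\gamma .
\end{equation}

\begin{lemma}\label{lem:rep}
For $\bp\in\cP$ and $\chi$ in the torus $(\R/\Z)^d$, there are finite-dimensional spaces $V_\bx$ and maps $\rho(\alpha)=\rho_{\bp,\chi}(\alpha):V_\by\to V_\bx$ that respect stacking and the skein relations. They are holomorphic in $\bp$, continuous in $\chi$, and have the following properties.
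\begin{enumerate}[(i)]
\item The $\rho(\gamma_e)$ are diagonal in an orthonormal basis of $V_\emptyset$. One basis vector $e_0$ has eigenvalues $w(p_e)$.
\item The functional $\ell_\bp(\alpha)=\int\langle e_0,\rho_{\bp,\chi}(\alpha)e_0\rangle\,d\chi$ is invariant under the Dehn twists about the $\gamma_e$.
\item Dragging a leg around a puncture or around another leg has finite order.
\item Let $\bp$ be real, and let the legs lie in the necks or near the punctures. Then $V_\bx$ has an inner product for which dragging a leg around its neck is unitary. A Dehn twist about $\gamma_e$ gives a unitary equivalence of $\rho_{\bp,\chi}$ with some $\rho_{\bp,\chi'}$, fixing $e_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use recoupling theory \cite{KL}; without legs this is the construction of \cite{DS}. Let $A$ be an indeterminate for the moment. Embed the dual tree in the ball bounded by the sphere, fix colors at its leaves, and attach one edge of color $1$ for each leg. The admissible colorings $(n_e)$ form a basis of the skein module of the ball, on which tangles act.

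Every tangle, and every change of attachment, is a product of three moves: sliding an edge of color $1$ past a vertex, twisting it around the edge that carries it, and creating or annihilating two adjacent legs. By the fusion rules, each move changes the colors by bounded amounts. Its coefficients are Laurent polynomials in $A$ and the $A^{n_e}$, divided by factors $A^{2(n_e+k)}-A^{-2(n_e+k)}$ with $k\in\Z$. Relations between tangles are thus identities between rational functions. They hold for all large admissible colorings, hence identically.

Now put $A=e^{i\pi/3}$ and $A^{n_e}=e^{i\pi(p_e+1/6)}$, with $p=\frac14$ at the leaves. No denominator vanishes, so we obtain an action on $\ell^2$ of the set of integer shifts of the colors. A loop around an edge of color $n$ acts by $-A^{2n+2}-A^{-2n-2}$. This is $w(p_e)$ at the zero shift $e_0$, and $0$ at a leaf. A full twist of an edge acts diagonally by $(-1)^nA^{n(n+2)}$. The ratio of its values at $n_e+k$ and $n_e$ is $(-1)^kA^{k(k+2)}A^{2kn_e}$. It has modulus one for real $p_e$ and is a root of unity at a leaf. Dehn twists, and dragging a leg around an edge, act by such ratios. The full twist of two legs has order three, by the skein relation.

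Finally, the action commutes with translating the shifts by $(6\Z)^d$. Decomposing it along the characters $\chi$ of this group gives $\rho_{\bp,\chi}$. A Dehn twist multiplies each translation by a constant, so it permutes the $\chi$ when $\bp$ is real. The functional $\ell_\bp$ is the diagonal matrix element at $e_0$ on $\ell^2$, which proves (ii).
\end{proof}

Dragging the legs and the punctures makes $V_\bx$ a flat vector bundle. Derivatives of its sections are always taken in flat frames.

\subsection{Extracting the Chebyshev coefficients}

\begin{lemma}\label{lem:const}
Each $\ell_\bp(\lambda)$ is a rational function of the $w(p_e)$. For integers $k_e\ge0$,
\[
\int_{([0,1]+i)^d}e^{2\pi i\sum k_ep_e}\,\ell_\bp(T_\lambda)\,d\bp=\mathbf 1\Big\{\lambda=\prod_e\gamma_e^{k_e}\Big\}.
\]
\end{lemma}

\begin{proof}
Write $i(\cdot,\cdot)$ for the geometric intersection number. Let $\beta$ be an essential loop and $\mu$ a multicurve with $n=i(\mu,\beta)>0$. A resolution of $\beta\mu$ that uses both smoothings contains a strand that turns back. Hence
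\begin{equation}\label{eq:top}
\beta\mu=A^nR_\beta\mu+A^{-n}R_\beta^{-1}\mu+(\text{multicurves meeting $\beta$ fewer than $n$ times}).
\end{equation}
Here $R_\beta$ changes the Dehn--Thurston twist coordinate at $\beta$ by one unit, so that $R_\beta^n$ is a Dehn twist. The same holds for $\mu\beta$ with $A$ inverted. Intersection numbers with loops disjoint from $\beta$ do not increase.

Suppose that $\lambda$ crosses $\gamma=\gamma_e$. \emph{We claim that no multicurve in the expansion of $\gamma T_\lambda$ contains $\gamma$.} The components of $\lambda$ that are disjoint from $\gamma$ factor out, so assume that its distinct components $\beta_1,\dots,\beta_r$ all cross $\gamma$. Every term $\mu$ satisfies $i(\mu,\beta_j)\le i(\gamma,\beta_j)$ for all $j$, and a term containing $\gamma$ has equality for all $j$. By \eqref{eq:top} and the definition of $T_k$, the terms with equality are the multicurves $\prod_jR_{\beta_j}^{\pm k_{\beta_j}}\gamma$. All their components meet some $\beta_j$, so such a term can contain $\gamma$ only if it equals $\gamma$. But its twist coordinates differ from those of $\gamma$. This proves the claim.

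Now apply $\ell_\bp$ to $\gamma T_{R_\gamma^j\lambda}$, for $j$ modulo $n=i(\lambda,\gamma)$. By Lemma~\ref{lem:rep}(i),(ii) and \eqref{eq:top}, the vector $v=(\ell_\bp(T_{R_\gamma^j\lambda}))_j$ satisfies $(w(p_e)-Q-Q^{-1})v=v'$ with $Q$ unitary. The entries of $v'$ are combinations of values $\ell_\bp(T_\mu)$, where $\mu$ does not contain $\gamma$ and meets $\bigcup_{e'}\gamma_{e'}$ fewer times than $\lambda$ does. Therefore
\[
\ell_\bp(T_\lambda)=\sum_\mu c_\mu(w(p_e))\,\ell_\bp(T_\mu),
\]
where the $c_\mu$ are rational, have poles in $[-2,2]$ and vanish at infinity.

Rationality follows by induction. Expand in the variables $\zeta_e=e^{-2\pi ip_e}$, with $|\zeta_e|>1$. The same induction shows that every monomial of $\ell_\bp(T_\lambda)$ has a negative exponent, so the integral vanishes. If $\lambda$ crosses no $\gamma_e$, it is a product of powers of the $\gamma_e$, and the lemma follows from $T_k(w(p_e))=\zeta_e^k+\zeta_e^{-k}$.
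\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:lam} given Theorem~\ref{thm:boot}]
Let $L(\lambda)$ be the word length defined in Section~\ref{sec:prelim}. It is at least the number of components of $\lambda$. By Lemma~\ref{lem:length}, $\sum Z_\lambda K^{L(\lambda)}<\infty$ for every $K$, and $|\ell_\bp(\lambda)|\le C^{1+L(\lambda)}$ locally uniformly on $\cP$. The changes of basis between the $\lambda$ and the $T_\lambda$ only remove components, and their coefficients grow at most exponentially. So we can write $\sum Z_\lambda\lambda=\sum Y_\lambda T_\lambda$, with $\sum|Y_\lambda|K^{L(\lambda)}<\infty$ for every $K$. For $\lambda=\prod\gamma_e^{k_e}$, Lemma~\ref{lem:const} gives
\[
Y_\lambda=\int_{([0,1]+i)^d}e^{2\pi i\sum k_ep_e}\,\Phi_\bp\,d\bp .
\]
By Theorem~\ref{thm:boot}, this is real-analytic on $\cT$, and in the cusp it unfolds to \eqref{eq:I}. The definition of $Y_\lambda$ involves no pants decomposition. This proves Theorem~\ref{thm:lam} and the assertions about $\cI_\lambda$. Formula \eqref{eq:main} is the coefficient of the empty multicurve, since $T_k(0)=2\cos(\pi k/2)$.
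\end{proof}

\section{A holomorphic observable}\label{sec:obs}

We first collect the percolation estimates that we need. We then construct the observable and derive its differential equations.

\subsection{Preliminaries on Bernoulli percolation}\label{sec:prelim}

Let $\Omega$ be the plane or a round disk of the Riemann sphere, with monochromatic boundary. Place legs $\bx,\by$ at midpoints of edges of the hexagonal lattice, in $\Omega$ or on its boundary. Following \cite{KS}, add to the interfaces, modulo $2$, fixed paths that pair up the legs. The result $\omega$ is a uniform configuration of disjoint loops and of arcs ending at the legs. Its law does not depend on the paths. In a disk without legs, it is the interface configuration of ordinary percolation. If all legs lie on $\partial\Omega$, it is percolation with alternating boundary colors.

The legs and the $z_i$ are the \emph{marked points}. The \emph{diagram} of $\omega$ is its isotopy class relative to them, with contractible loops removed. Pulling $\bx$ up and $\by$ down makes it a tangle. Let $\cE$ be the event that no loop separates a single $z_i$ from all other marked points. Outside $\cE$ we have $\rho(\omega)=0$.

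We use Russo--Seymour--Welsh (RSW) bounds freely, as well as the following standard \emph{coupling property} \cite{GPS,Cam}. Take two connected sets of hexagons in $B(z,\eps)$, and condition two percolations on black arms from these sets to $\partial B(z,r)$. They can be coupled so that, with probability $1-O((\eps/r)^c)$, they share a black circuit in the annulus and agree outside it. The next two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:conv}
Suppose that all legs, if any, lie on $\partial\Omega$. For each diagram $\lambda$, the quantity $\pi_\delta^{-N}\P(\cE,\text{ the diagram is }\lambda)$ converges. The limit is continuous and conformally covariant, with exponent $2h$ at the $z_i$ and $0$ at the legs. It gives a local martingale for $\mathrm{SLE}_6$ started at any leg.
\end{lemma}

Draw disjoint parallel rays from the marked points to infinity. The \emph{word length} $L(\omega)$ is the least number of intersections of the diagram with these rays. Let $\cA\supset\cE$ be the event that the cluster of each $z_i$ leaves $B(z_i,r_i)$, where $100r_i$ is the distance from $z_i$ to the nearest other marked point. As $\delta\to0$, $\pi_\delta^{-N}\P(\cA)$ tends to a constant times $\prod r_i^{-2h}$; see \cite{GPS,Cam}.

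\begin{lemma}\label{lem:length}
Let the marked points lie in a fixed bounded set, at mutual distances at least $r$. For every $K$ there is $C$ such that $\E[K^{L(\omega)}\mathbf 1_\cE\mid\cA]\le Cr^{-C}$ for small $\delta$. Moreover $\|\rho(\omega)\|\le K_0^{1+L(\omega)}$. The constant $K_0$ is uniform in $\chi$, in $\bp$ on compact subsets of $\cP$, and in $\bz$ on compact subsets of $\cT$ or on the part $|\Im t_e|\le2\pi$ of the cusp.
\end{lemma}

In the last case $z_N$ is moved to a finite position by a fixed M\"obius map.

\subsection{The BPZ equations in the bulk}

\begin{proposition}\label{prop:F}
In the full plane, the limit
\[
F(\bx,\by;\bz)=\lim_{\delta\to0}\pi_\delta^{-N}\,\E[\rho(\omega)]\in\mathrm{Hom}(V_\by,V_\bx)
\]
exists, and is continuous and M\"obius covariant. It has the following properties.
\begin{enumerate}[(a)]
\item It is holomorphic in $\bx$ and antiholomorphic in $\by$. It grows at most like a fixed power when marked points approach each other, and it has no singularity at $x_a=y_b$.
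\item For each top leg $x_a$, in the sense of distributions in $\bz$,
\begin{equation}\label{eq:bpz}
\Big[3\partial_{x_a}^2+\sum_{b\ne a}\frac{2\,\partial_{x_b}}{x_b-x_a}+\sum_i\Big(\frac{2\,\partial_{z_i}}{z_i-x_a}-\frac{2h}{(z_i-x_a)^2}\Big)\Big]F=0.
\end{equation}
Each bottom leg gives the conjugate equation.
\item Join two nearby top legs $x_1,x_2$ by a short arc above the diagram, called a \emph{cap}. The capped function is holomorphic across $x_1=x_2$, where it equals the function without these two legs. The same holds for bottom legs.
\end{enumerate}
\end{proposition}

\begin{proof}
We first work in a round disk $\Omega$, with $F_\Omega^\delta=\pi_\delta^{-N}\E[\rho(\omega)]$. By Lemma~\ref{lem:length}, $\|F^\delta_\Omega\|\le Cr^{-C}$. By the same lemma and Cauchy--Schwarz, events of small probability given $\cA$ contribute little.

\emph{Step 1: discrete holomorphicity.} We repeat the grouping of \cite{KS}. Let $m_1,m_2,m_3$ be the midpoints around a vertex, in counterclockwise order. Group the configurations with $x_a\in\{m_1,m_2,m_3\}$ into triples that agree outside the three half-edges at this vertex. Either one or three of the outer half-edges are occupied. In the first case the three diagrams are equal. In the second they are $\alpha_1,\alpha_2,\alpha_3$. By \eqref{eq:three}, $\sum_ke^{2\pi ik/3}F^\delta_\Omega(m_k)=0$. So discrete contour integrals in $x_a$ vanish. Bottom legs give the conjugate statement.

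\emph{Step 2: equicontinuity in the legs.} Move a leg $x$ by at most $\eps$, by adding a short path. The diagram is merely dragged along, unless a second strand joins $B(x,2\eps)$ to distance $r/4$. Suppose that $B(x,\sqrt\eps)\subset\Omega$, and reveal the strand from $x$ until it leaves this ball. What remains in the ball is percolation with monochromatic conditions along that strand, and a second strand requires an arm of the other color. If instead $x$ is within $\sqrt\eps$ of $\partial\Omega$, a second strand gives three crossings of a long half-annulus, and hence an arm. In both cases the probability is $O(\eps^c)$.

\emph{Step 3: the limit.} By Morera's theorem, subsequential limits are holomorphic in $\bx$ and $\bar\by$. They are continuous up to $\partial\Omega$, so they are determined by their values when all legs lie on $\partial\Omega$. These values are given by Lemma~\ref{lem:conv}. Hence $F_\Omega^\delta$ has a limit $F_\Omega$, which is continuous in $\bz$ and covariant under M\"obius maps between disks. Now shrink the complement of $\Omega$ to an unmarked point. With probability tending to one, uniformly in small $\delta$, a monochromatic circuit separates it from the marked points, and then the diagrams in $\Omega$ and in the plane agree. So $F=\lim F_\Omega$ exists and is M\"obius covariant.

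\emph{Step 4: the equation.} Let $\Omega$ be the upper half-plane. When all legs are real, the martingale property and It\^o's formula show that $F_\Omega$ is a weak solution of \eqref{eq:bpz} with the additional terms
\[
\sum_b\frac{2\,\partial_{\bar y_b}}{\bar y_b-x_a}+\sum_i\Big(\frac{2\,\partial_{\bar z_i}}{\bar z_i-x_a}-\frac{2h}{(\bar z_i-x_a)^2}\Big).
\]
Apply this operator to $F_\Omega$ with the legs in the bulk, and integrate against a test function of $\bz$. The result is holomorphic in $\bx,\bar\by$ and has zero boundary values, so it vanishes. Translate all marked points by $iR$ and let $R\to\infty$. The additional terms tend to zero as distributions, which proves (b).

The section $F$ has no monodromy around $x_a=y_b$, so it has at most a pole there. A pole of order $k\ge1$ would give $\partial_{x_a}^2F$ a pole of order $k+2$, which no other term of \eqref{eq:bpz} can cancel. This proves (a).

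\emph{Step 5: caps.} Let $|x_1-x_2|=\eps$. Couple the configurations with and without these legs by a path in $B(x_1,2\eps)$. With probability $1-O(\eps^c)$, no strand joins this ball to a fixed distance. The capped diagram then differs from the other one by a link in a ball, whose value is $1$.

In general, let $n$ be the number of crossings of $B(x_1,4\eps)\setminus B(x_1,2\eps)$. In a disk with two marked points, each strand can be isotoped to meet the segment between them at most once. So the capped diagram is a combination of at most $2^n$ planar diagrams that agree with $\omega$ outside $B(x_1,4\eps)$, with coefficients of modulus one. The proof of Lemma~\ref{lem:length} bounds their word lengths, and $n$, by variables whose exponential moments are uniform in $\eps$. The capped function therefore converges as $x_2\to x_1$ to the function without these legs. It is single-valued, so (c) follows.
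\end{proof}

\section{Holomorphic factorization}\label{sec:fact}

In this section we separate the dependence of $F$ on $\bz$ and $\bar\bz$, and bound its growth in the cusp. Let $M\in\{d,d+1\}$ be even, and take $M$ top legs and $M$ bottom legs. Let $W(\bz)$ be the span of the sections $\bx\mapsto F(\bx,\by;\bz)v$, over all $\by$ and $v\in V_\by$. Every statement about top legs has a mirror image for bottom legs. All constants are uniform in $\chi$, and in $\bp$ on compact subsets of $\cP$.

\subsection{A Bernstein-type inequality}

In the cusp, we describe a point $x$ of the neck $e$ by the coordinate $X$ given by
\[
x=z(e)+s_{e^+}\,q_e^{1/2}X .
\]
The \emph{standard torus} consists of the configurations with one leg at $X=e^{i\theta_e}$ in each neck and, if $M=d+1$, a last leg at $x=10e^{i\theta_0}$.

\begin{lemma}\label{lem:bern}
Let $f\in W(\bz)$.
\begin{enumerate}[(a)]
\item The supremum of $\|f\|$ on a compact set of leg configurations is at most $C$ times its $L^2$ norm on any given product of disjoint circles. The constant is locally uniform in $\bz$. In particular $\dim W(\bz)<\infty$.
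\item Let $\bp$ be real, let $\bz$ be in the cusp, and let $\|f\|_2$ be the $L^2$ norm on the standard torus. Then $\|f\|\le C\|f\|_2$ for $|\Im\theta_e|\le1$. If all legs lie in one neck, with $|X|\asymp1$ and mutual distances $\asymp1$, then $\|f\|\le Ce^{C\sum\Re t_e}\|f\|_2$. The constants do not depend on $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (b) first. By Lemma~\ref{lem:rep}(iv) we may assume that $|\Im t_e|\le2\pi$. Freeze all legs but one. Then $f$ is a holomorphic section of a flat bundle on a sphere with $N+M-1$ punctures, and we may assume that it is not zero. This surface consists of boundedly many pieces of bounded geometry, together with long cylinders and punctured disks. On the cylinders and disks the monodromy preserves a metric, by Lemma~\ref{lem:rep}(iii),(iv). On the other pieces, interpolate these flat metrics by a comparable metric of bounded curvature.

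Let $u=\log\|f\|$ and $\nabla^2u=2\pi(\nu_+-\nu_-)$. Since $f$ is holomorphic, $\nu_-$ is dominated by the curvature together with atoms at the punctures. The atoms are bounded, by the power bound from Lemma~\ref{lem:length}. So $\nu_-$ has bounded mass. So does $\nu_+$, because the total mass of $\nabla^2u$ on the sphere is zero.

Use the coordinate $X$ in which the circle of the free leg is the unit circle, and let $[X,Y]\le1$ be the chordal distance. Up to a constant, $u(X)=\int\log[X,Y]\,d(\nu_+-\nu_-)(Y)$. The mean of $\log[\cdot,Y]$ over the unit circle is bounded uniformly in $Y$. Hence
\[
u(X)\le\frac1{2\pi}\int_0^{2\pi}u(e^{i\theta})\,d\theta+C+\int\log\frac1{[X,Y]}\,d\nu_-(Y).
\]
The last integral is $O(1)$ for $|\log|X||\le1$. It is $O(\sum\Re t_e)$ at the positions in the second assertion. By Jensen's inequality, the first term is at most the logarithm of the $L^2$ norm on the circle. Apply this to the legs one after another, treating last the leg whose circle lies in the given neck. This proves (b).

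The proof of (a) is the same, without long cylinders. We cover the compact set by small polydisks and, if necessary, pass through an intermediate family of circles to keep the legs apart. By Montel's theorem the unit ball of $W(\bz)$ is then precompact, so the dimension is finite.
\end{proof}

\subsection{Separating the two chiralities}

\begin{proposition}\label{prop:fact}
There is a finite decomposition $F=\sum_kf_k(\bx;\bz)\otimes g_k(\bar\by;\bar\bz)$, in which each $f_k(\cdot\,;\bz)\in W(\bz)$ is holomorphic on $\cT$ and solves \eqref{eq:bpz}, and the $g_k$ have the mirror properties. The first assertion of Theorem~\ref{thm:boot} holds.
\end{proposition}

\begin{proof}
Fix three punctures at $0,1,\infty$, and eliminate the derivatives in them by covariance. Then \eqref{eq:bpz} expresses $\sum_i\frac{z_i(z_i-1)}{z_i-x_a}\partial_{z_i}F$ through derivatives in the top legs. The sum runs over the $d$ free punctures. The Cauchy matrix $(1/(z_i-x_a))_{i,a\le d}$ is invertible, so
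\begin{equation}\label{eq:garnier}
\partial_{z_i}F=\cD_iF,\qquad\partial_{\bar z_i}F=\overline\cD_iF.
\end{equation}
Here $\cD_i$ is a second order operator in $\bx$ with holomorphic coefficients, and $\overline\cD_i$ acts in $\bar\by$. It follows that $F$ is smooth in $\bz$.

Locally in $\bz$, regard $F$ as the kernel of a finite-rank operator between $L^2$ spaces on products of circles. By Lemma~\ref{lem:bern}(a) and Cauchy's estimates, $\cD_i$ is bounded on its range $W(\bz)$, locally uniformly in $\bz$, and likewise on the other side. Every exterior power therefore satisfies $\|d(\wedge^rF)\|\le C\|\wedge^rF\|$. By Gr\"onwall's inequality it vanishes everywhere or nowhere. So $F$ has constant rank, and $W$ is a smooth bundle.

By \eqref{eq:garnier}, the smooth sections of $W$ are preserved by $\partial_{\bar z_i}$ and by $\partial_{z_i}-\cD_i$. The local frame of $W$ that is dual to a set of point evaluations is thus holomorphic in $\bz$. In this frame and its mirror image, $F$ is an invertible matrix $\mathsf c$ satisfying $\partial\mathsf c=\mathsf a\mathsf c$ and $\bar\partial\mathsf c=\mathsf c\mathsf b$, where $\mathsf a$ is a holomorphic $1$-form and $\mathsf b$ an antiholomorphic one. Since $\mathsf c$ is invertible, both connections are flat. In flat frames $\mathsf c$ is constant. These frames extend to $\cT$, which is simply connected, and this gives the decomposition. All the equations \eqref{eq:bpz} pass to the $f_k$, since the $g_k$ are linearly independent and antiholomorphic.

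Replacing $\bar\bz$ by an independent variable extends $F$ to $\cT\times\overline\cT$. By Gr\"onwall's inequality again, the extension is locally bounded, uniformly in $\chi$ and locally uniformly in $\bp$. By normal families it is continuous in these parameters. Cap all the legs in pairs, use Proposition~\ref{prop:F}(c) and the maximum principle, and integrate the $(e_0,e_0)$ entry over $\chi$. This gives the extension of $\Phi_\bp$.
\end{proof}

\subsection{Growth in the cusp}

For a solution $f$ of \eqref{eq:bpz}, write $f^\circ=f\prod_eq_e^{m_eh}$.

\begin{lemma}\label{lem:neck}
Suppose that each leg lies in a neck with $|X|\asymp1$, or near the circle $|x|=10$. If $x_a$ lies in the neck $e$, then \eqref{eq:bpz} reads
\begin{equation}\label{eq:neck}
\Big[3(X_a\partial_{X_a})^2+\sum_{b}\frac{X_b+X_a}{X_b-X_a}\,X_b\partial_{X_b}+2\partial_{t_e}+q_e^{1/2}\mathcal R\Big]f^\circ=0.
\end{equation}
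The sum runs over the other legs in this neck. The operator $\mathcal R$ has first order in $t$ and in the legs. Its coefficients are holomorphic in the legs and in the $q_{e'}^{1/2}$ near $q=0$.
\end{lemma}

\begin{proof}
Translate $z(e)$ to $0$ and write $x=x_a$. Multiply \eqref{eq:bpz} by $x^2$, and add the covariance identity for the affine vector field $(u+2x)\partial_u$. We obtain $3(x\partial_x)^2-h$ plus the action of the vector field
\[
v(u)=u+2x+\frac{2x^2}{u-x}=\frac{u(u+x)}{u-x}
\]
on the other top legs and the finite punctures. This field moves $\log(u-u')$ at speed $1-2x^2/((u-x)(u'-x))$. Up to $q_e^{1/2}$ times a holomorphic function, the speed is $-1$ if both points are inside the neck, and $+1$ if both are outside or one is on each side.

Our coordinates are linear combinations of such logarithms. To leading order, $t_e$ therefore has speed $2$, the legs in the neck $e$ move as in \eqref{eq:neck}, and the other coordinates are fixed. The weights contribute $h\sum_{i<N}v'(z_i)-h\approx(N-2-2m_e)h$. Restoring the normalization at the top vertex contributes $-(N-2)h$. The total $-2m_eh$ is absorbed by passing to $f^\circ$.
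\end{proof}

From now on we write $t'$ for the independent variable that replaces $\bar t$, and put
\[
\Phi^\circ(t,t')=e^{-h\sum m_e(t_e+t_e')}\,\Phi_\bp(t,t').
\]
Define $G_e(X_1,X_2;t,t')$ like $\Phi^\circ$, but leaving one capped pair of top legs at positions $X_1,X_2$ in the neck $e$. It is holomorphic near the diagonal $X_1=X_2$. We continue it as $X_2$ turns along a circle $|X_2|<|X_1|$, and write $G_e^\pm$ for the result of one turn in the positive or negative direction. Then:
\begin{enumerate}[(G1)]
\item $G_e(X,X)=\Phi^\circ$;
\item $G_e$ satisfies \eqref{eq:neck} for two legs, with $a=1$;
\item $e^{-i\pi/3}G_e^++e^{i\pi/3}G_e^-=w(p_e)\,G_e$.
\end{enumerate}
For $t'=\bar t$, the first two properties are Proposition~\ref{prop:F}. For the third, note that a positive turn composes the cap with $\mathsf M^{-1}$. The loop in \eqref{eq:drag} misses the cap, so it acts on $e_0$ by $w(p_e)$. All three properties extend to independent $t,t'$ by analyticity.

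\begin{proposition}\label{prop:temp}
For real $\bp$ in a compact subset of $\cP$, there are $C$ and $t_0$ such that
\[
|\Phi^\circ(t,t')|\le C\prod_ee^{C\Re(t_e+t'_e)}(1+|t_e|+|t_e'|)^C\qquad\text{when all }\Re t_e,\Re t'_e\ge t_0 .
\]
The same bound holds for $G_e$, locally uniformly in $X_1,X_2$.
\end{proposition}

\begin{proof}
Let $f$ be a linear combination of the $f_k$. On the standard torus, solve the $d$ equations \eqref{eq:neck} for the derivatives in $t$. By Lemma~\ref{lem:bern}(b) and Cauchy's estimates,
\[
\big\|\partial_{t_e}f^\circ-\tfrac32\partial_{\theta_e}^2f^\circ\big\|_2\le Ce^{-\Re t_e/2}\|f^\circ\|_2,
\qquad\|\partial^2_{\theta_e}f^\circ\|_2\le C\|f^\circ\|_2 .
\]
The bundle on the torus is unitary, so $\partial_{\theta_e}^2$ is symmetric. The derivative of $\log\|f^\circ\|_2$ is therefore $O(1)$ in the direction $\Re t_e$, and $O(e^{-\Re t_e/2})$ in the direction $\Im t_e$.

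To reach $t$ from a fixed real base point, first increase $\Re t_e$ by $2\log(1+|\Im t_e|)$, then move vertically, and then adjust $\Re t_e$. Along this path the norm grows by at most $\prod_eCe^{C\Re t_e}(1+|t_e|)^C$. Do the same in $t'$. The second part of Lemma~\ref{lem:bern}(b), with the maximum principle for the capped pairs, transfers the bound to $\Phi^\circ$ and $G_e$.
\end{proof}

\section{Derivation of the bootstrap formula}\label{sec:boot}

We now prove \eqref{eq:boot}. In Section~\ref{sec:exp} we obtain an expansion with unknown coefficients, for real $\bp$. In Section~\ref{sec:constants} we compute the coefficient when all $p_e$ are close to $\frac16$. In Section~\ref{sec:cont} we conclude by analytic continuation.

\subsection{The expansion for real momenta}\label{sec:exp}

Let $\bp\in\cP$ be real. By Proposition~\ref{prop:temp} and the Paley--Wiener--Schwartz theorem,
\[
\Phi^\circ(t,t')=\big\langle\widehat\Phi(E,E'),\,e^{-t\cdot E-t'\cdot E'}\big\rangle
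\]
for a distribution $\widehat\Phi$ supported in $[-C,\infty)^{2d}$. The same holds for $G_e$. Under this transform, $\partial_{t_e}$ becomes multiplication by $-E_e$, and $q_e^{1/2}$ becomes translation by $\frac12$ in $E_e$. So (G1)--(G3) make sense for any distributions supported in a translated orthant. In particular they make sense for formal series, viewed as sums of point masses.

For $E\in\C$, let $g_E(\xi)$ be the solution of
\begin{equation}\label{eq:ode}
3(\xi\partial_\xi)^2g+\frac{\xi+1}{\xi-1}\,\xi\partial_\xi g=2Eg
\end{equation}
that is holomorphic at $\xi=1$ and has $g_E(1)=1$. The exponents at $1$ are $0$ and $\frac13$, so $g_E$ exists and is entire in $E$. If $E=\Delta(p)$, the exponents at $0$ are $\frac16\pm p$. Hence
\begin{equation}\label{eq:gmon}
e^{-i\pi/3}g_E^++e^{i\pi/3}g_E^-=\widetilde w(E)\,g_E,
\end{equation}
where $\widetilde w$ is the entire function given by $\widetilde w(\Delta(p))=w(p)$.

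\begin{lemma}\label{lem:formal}
For every $\bj\in\Z^d$ and every $e$, there is a formal series $G_e$ that satisfies (G1)--(G3) with $\cF^\circ_{\bp+\bj}$ in place of $\Phi^\circ$.
\end{lemma}

\begin{proof}
On the Verma module of weight $E=\Delta(p_e+j_e)$, define $\Psi(X_1,X_2)$ by two rules. Its matrix element between highest weight vectors is $g_E(X_2/X_1)$, and
\[
[L_n,\Psi]=(X_1^{n+1}\partial_{X_1}+X_2^{n+1}\partial_{X_2})\Psi .
\]
Thus $\Psi$ is a product of two primary fields of weight $0$. Equation \eqref{eq:ode} says that the singular vector $3L_{-1}^2-2L_{-2}$ at $X_1$ vanishes between highest weight vectors, and hence between all vectors. Insert $\Psi$ in the middle of the edge $e$ in the definition of the block. By the Ward identities \cite{BPZ}, the resulting series solves \eqref{eq:bpz}, which is (G2). Each matrix element of $\Psi$ is obtained from $g_E$ by a differential operator with Laurent polynomial coefficients, so \eqref{eq:gmon} gives (G3). Induction on the level shows that $\Psi(X,X)$ is the identity, which is (G1).
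\end{proof}

For a small $c_0>0$, let $\cK$ be the support of Lebesgue measure restricted to
\[
\{p\in\R:\ \mathrm{dist}(6kp,\Z)\ge c_0k^{-2}\text{ for all }k\ge1\}.
\]
This set is closed and $1$-periodic, and it stays away from $\frac16\Z$. Its complement has density $O(c_0)$. Write
\[
\Lambda=2+|\bp|^2+|\bn|+|\bn'| .
\]

\begin{proposition}\label{prop:exp}
There is a function $c$ on $\cK^d$ such that $|c(\bp)a_\bn(\bp)a_{\bn'}(\bp)|\le C^\Lambda$, and such that \eqref{eq:boot} holds for $\bp\in\cK^d$ and small $q$, with $c$ in place of $D$.
\end{proposition}

\begin{proof}
Since $\Phi_\bp$ is periodic, we may take $\bp\in[0,1]^d$. Fix $t'$, and let $\hat f$ be the transform of $\Phi^\circ$ in $t$. Suppose that $\hat f\ne0$, and let $E^0$ minimize $\sum_eE_e$ on its support.

Expand $G_e$ in powers of $X_1-X_2$. By (G2), the coefficient of order $k$, multiplied by $k(3k-1)$, is determined by the earlier ones. The recursion starts from (G1). The terms that come from $q_e^{1/2}\mathcal R$ raise $\sum E_{e'}$ by at least $\frac12$, so they vanish near $E^0$. What is left is the recursion for \eqref{eq:ode}. Near $E^0$ we therefore have
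\[
\widehat G_e=g_{E_e}(X_2/X_1)\,\hat f,
\]
first near the diagonal and then by analytic continuation. Comparing (G3) with \eqref{eq:gmon} gives
\[
\big(\widetilde w(E_e)-w(p_e)\big)\hat f=0\quad\text{near }E^0,\text{ for every }e .
\]
The zeros of this factor are simple, and they are the points $\Delta(p_e+j)$ with $j\in\Z$. So $E^0_e=\Delta(p_e+j_e)$ for some $\bj$, and $\hat f$ is a point mass near $E^0$.

Subtract the corresponding multiple of $\cF^\circ_{\bp+\bj}$. By Lemma~\ref{lem:formal}, (G1)--(G3) still hold, so we can repeat the argument. Only finitely many $\bj$ lie below any given level. Hence $\hat f$ is a locally finite combination of the series $\cF^\circ_{\bp+\bj}$.

The same is true in $t'$, so $\widehat\Phi$ is a combination of products $\cF^\circ_{\bp+\bj}\otimes\cF^\circ_{\bp+\bj'}$. By Lemma~\ref{lem:rep}(ii), $\Phi^\circ$ is invariant under $(t_e,t_e')\mapsto(t_e+2\pi i,t_e'-2\pi i)$. Thus $E-E'\in\Z^d$ on the support. Since
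\begin{equation}\label{eq:gap}
\Delta(p+j)-\Delta(p+j')\in3p(j-j')+\tfrac12\Z
\end{equation}
and the $p_e$ are irrational, only $\bj=\bj'$ occurs. Call its coefficient $c(\bp+\bj)$.

By \eqref{eq:gap} and the definition of $\cK$, a point of the support with $|E|+|E'|\le\Lambda$ is at distance at least $1/(C\Lambda)$ from all the others. Test $\widehat\Phi$ against a bump function of this width. By Proposition~\ref{prop:temp}, the mass at the point is at most $C^\Lambda$, uniformly on $\cK^d$. This is the stated bound. It makes the series converge for small $q$, and the sum is the Laplace transform of $\widehat\Phi$.
\end{proof}

\subsection{The structure constants}\label{sec:constants}

We use two exact results on $\mathrm{CLE}_6$. Let $\CR$ denote the conformal radius, and let the momenta lie in $[0,\frac14)$. By \cite{SSW}, the outermost loop $\eta$ around $0$ in the unit disk satisfies
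\begin{equation}\label{eq:ssw}
\E\big[w(p)\,\CR(\eta,0)^{-2\Delta(p)}\big]=1.
\end{equation}
In the full plane, let $\eta_i$ be the outermost loop that separates $u_i$ from the other two of the points $u_1,u_2,u_3$. Write $\Delta_i=\Delta(p_i)$. There is a function $n>0$, with $n(\frac16)=1$, such that
\begin{equation}\label{eq:acsw}
\E\prod_{i=1}^3w(p_i)\,\CR(\eta_i,u_i)^{-2\Delta_i}
=\widehat C(p_1,p_2,p_3)\prod_{i=1}^3n(p_i)\,|u_i-u_{i+1}|^{2(\Delta_{i+2}-\Delta_i-\Delta_{i+1})},
\end{equation}
with indices modulo $3$. This is \cite[Theorem 1.5]{ACSW}, in the conformal radius form through which it is proved there.

Call a point \emph{ordinary} if we treat it like the $z_i$: on the lattice we forbid interfaces that separate it from the other points, divide by $\pi_\delta$, and let $\delta\to0$. Such limits exist by the proof of Lemma~\ref{lem:conv}.

\begin{lemma}\label{lem:ord}
Formula \eqref{eq:acsw} remains true if some of the points are ordinary, provided that for these points we put $p_i=\frac14$ and $n(p_i)=1$ on the right.
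\end{lemma}

\begin{proof}
Let $p_1\uparrow\frac14$, and let $H$ be the product of the factors at $u_2$ and $u_3$. By \eqref{eq:ssw} and RSW, $\E[\CR(\eta_1,u_1)^{-5/48}H]=\infty$. For fixed $\eps$, the part of this expectation where $\eta_1\not\subset B(u_1,\eps)$ is finite. Indeed, a small conformal radius then requires two arms of different colors, whose exponent is $\frac14>\frac5{48}$ \cite{SW}, and arm events near different points are independent. So the left side of \eqref{eq:acsw} concentrates on the event $\eta_1\subset B(u_1,\eps)$.

Fix a small $r\gg\eps$, and condition on the outermost interface around $u_1$ that is contained in $B(u_1,r)$. Outside it, we see percolation conditioned on an arm from that interface to $\partial B(u_1,r)$. By the coupling property, when this interface lies in $B(u_1,\eps)$ we may replace it by the hexagon at $u_1$, with an error that vanishes with $\eps$. The same arm bounds give the required uniform integrability of $H$. So there is a function $a(p_1)$, independent of the other two points and their momenta, such that the left side divided by $a(p_1)$ tends to the expectation in which $u_1$ is ordinary.

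It follows that $n(p_1)/a(p_1)$ tends to a constant $\kappa>0$. We can repeat the argument at $u_2$ and $u_3$. With two ordinary points and $p_3=\frac16$, the formula becomes $P_2=\kappa^2|u_1-u_2|^{-4h}$. Our choice of $\pi_\delta$ gives $\kappa=1$.
\end{proof}

\begin{proposition}\label{prop:const}
There is $\eps_0>0$, depending only on $N$, such that $c(\bp)=D(\bp)$ whenever $\bp\in\cK^d$ and all $|p_e-\frac16|<\eps_0$.
\end{proposition}

\begin{proof}
Let all the $t_e$ equal a real number $t\to\infty$. By Proposition~\ref{prop:exp},
\[
\Phi_\bp=(c(\bp)+o(1))\prod_e|q_e|^{2\Delta(p_e)-2m_eh}.
\]
We compute the same asymptotics on the lattice, letting $\delta\to0$ first. The point $z_N=\infty$ is understood as a limit, and its arm in $\cA$ extends down to a fixed radius. Then $\pi_\delta^{-N}\P(\cA)\asymp\prod|q_e|^{-2m_eh}$.

Note that $w(\frac16)=1$ and $\Delta(\frac16)=0$. The weights below are products of factors $w(p_e)^k$ and $\CR^{-2\Delta(p_e)}$. By Lemma~\ref{lem:length}, RSW and Jensen's inequality, their fourth moments given $\cA$ are $O(e^{\eps t})$, where $\eps\to0$ as $\eps_0\to0$. For small $\eps_0$ we may therefore discard events of conditional probability $O(e^{-ct})$, where $c$ does not depend on $\bp$.

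\emph{Step 1: multicurves that cross a neck.} Dehn twists reduce the twist coordinates of a multicurve to the size of its intersection numbers. So $|\ell_\bp(\lambda)|\le C^{1+\sum i(\lambda,\gamma_e)}\prod w(p_e)^{k_{\gamma_e}}$. The number $i(\lambda,\gamma_e)$ is at most the number of crossings of one annulus of fixed modulus in the neck, which has all exponential moments. It is positive only if an interface crosses the whole neck, which has probability $O(e^{-ct})$. We may thus replace $\Phi_\bp$ by $\lim\pi_\delta^{-N}\E[H]$, where
\[
H=\mathbf 1\{\cE,\text{ and each essential interface is isotopic to some }\gamma_e\}\prod_ew(p_e)^{k_{\gamma_e}}.
\]

\emph{Step 2: soft points.} We extend this definition by allowing \emph{soft} points, each with a momentum $p$ and a disk. List the peripheral interfaces around a soft point $u$ as $\eta_1,\eta_2,\dots$, going towards $u$. Let $\eta_k$ be the first one that lies in the disk. Instead of forbidding these interfaces, we insert the factor $w(p)^k\CR(\eta_k,u)^{-2\Delta(p)}$. By \eqref{eq:ssw}, this expression is a martingale in $k$ in the scaling limit. The stopping index has exponential tails, so for small $\eps_0$ optional stopping lets us replace it by $1$. Expectations with three marked points are therefore given by Lemma~\ref{lem:ord}.

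\emph{Step 3: cutting a neck.} Fix $e$. Let $H'$ be the weight with just two points, $z(e)$ and $\infty$. Both are soft with momentum $p_e$, and their disks are the two sides of the middle third of the neck. We start both lists of loops at an auxiliary point in that middle third. By \eqref{eq:acsw} with $p_3=\frac16$, $\E[H']\to n(p_e)^2$. Let $H_{\rm out}$ be $H$ with everything inside the neck replaced by the soft point $z(e)$. Let $H_{\rm in}$ be $H$ with everything outside the neck replaced by the soft point $\infty$.

Take independent percolations $\omega,\omega'$, and $ct$ disjoint dyadic annuli in the middle third of the neck. For each annulus, form four configurations by using $\omega$ or $\omega'$ on either side of its middle circle. Call the annulus \emph{good} if all four contain a black circuit on each side of that circle and a black path joining the two circuits. By RSW and the Harris inequality, the annuli are good independently with probability bounded below. So we may assume that one of them is good.

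Exchange $\omega$ and $\omega'$ inside the middle circle of the outermost good annulus. This is a measure-preserving involution. No non-contractible interface lies between the two circuits, and none crosses them. The involution therefore turns $H(\omega)H'(\omega')$ into the product of $H_{\rm out}$ and $H_{\rm in}$ for the two new configurations. Up to a negligible error,
\[
\E[H]\,\E[H']=\E[H_{\rm out}]\,\E[H_{\rm in}].
\]

\emph{Step 4: conclusion.} Cut all the necks in turn. By Lemma~\ref{lem:ord}, a vertex $v$ with upper edge $e$ and lower edges $e',e''$ contributes
\[
\widehat C(p_e,p_{e'},p_{e''})\,n(p_e)n(p_{e'})n(p_{e''})\,|s_v|^{2(\Delta(p_e)-\Delta(p_{e'})-\Delta(p_{e''}))}.
\]
Each internal edge contributes $n(p_e)^{-2}$. The product is $D(\bp)\prod|q_e|^{2\Delta(p_e)-2m_eh}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:boot} by analytic continuation}\label{sec:cont}

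Choose $c_0$ so small that $\cK$ has positive measure within distance $\eps_0$ of $\frac16$. Choose $\eps_1<\frac1{20}$ so that the connected open set
\[
\cU=\{p\in\C:\ |\Im p|<2,\ \mathrm{dist}(p,\tfrac16\Z)>\eps_1\}
\]
contains $\cK$.

\begin{lemma}\label{lem:cD}
We have $c=D$ almost everywhere on $\cK^d$.
\end{lemma}

\begin{proof}
Let $\phi_m(\bp)$ be the value of $\Phi^\circ$ when all $t_e$ and $t_e'$ equal a large integer $m$. It is holomorphic on $\cP$. By Lemma~\ref{lem:length}, $|\phi_m|\le Ce^{Cm}$ on any bounded part of $\cU^d$. On $\cK^d$ it is a convergent combination of the sequences $\zeta_{\bj,n}^m$, where $\zeta_{\bj,n}=\exp(-n-2\sum_e\Delta(p_e+j_e))$. The term $(\bj,n)=(0,0)$ has coefficient $c(\bp)$. Let $\sigma$ be the shift in $m$, and put
\[
\psi_m=\zeta_{0,0}^{-m}\Big(\prod_{0<|\bj|^2+n\le J}(\sigma-\zeta_{\bj,n})\,\phi\Big)_m,
\qquad\Pi=\prod_{0<|\bj|^2+n\le J}(\zeta_{0,0}-\zeta_{\bj,n}).
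\]
The function $\Pi$ is entire and not identically zero.

Fix a large bounded part of $\cU^d$. There $|\psi_m|\le C_Je^{Cm}$, with $C$ independent of $J$. On its intersection with $\cK^d$ we have $\psi_m=c\,\Pi+O(e^{-b_Jm})$, where $b_J\to\infty$ as $J\to\infty$. Apply the two-constants theorem to $\psi_{m+1}-\psi_m$, in each variable. For large $J$, it shows that $\psi_m$ converges uniformly on any given relatively compact subdomain. The limit is holomorphic and equals $c\,\Pi$ on $\cK^d$. By Proposition~\ref{prop:const} it equals $D\,\Pi$ on a real set of positive measure, hence everywhere.
\end{proof}

By continuity, the bound of Proposition~\ref{prop:exp} now gives
\begin{equation}\label{eq:bound}
|D(\bp)\,a_\bn(\bp)\,a_{\bn'}(\bp)|\le C^\Lambda
\end{equation}
for all $\bp\in\cK^d$.

\begin{lemma}\label{lem:complex}
With a larger constant, \eqref{eq:bound} holds for all $\bp\in\cU^d$.
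\end{lemma}

\begin{proof}
Fix $\bp^0\in\cU^d$ and $\bn,\bn'$, and let $\Lambda$ be the corresponding number. We first prove a crude bound on the polydisk of radius $\sqrt\Lambda$ about $\bp^0$.

Put $p_{r,s}=(2r-3s)/6$. The inverse Gram matrix at level $n$ becomes polynomial after multiplication by $\prod_{rs\le n}(p^2-p_{r,s}^2)$. Indeed, for generic central charge the order of each zero of the Kac determinant equals the dimension of the kernel, so the poles are simple; the case $c=0$ follows by continuity. The entries of the inverse are bounded at infinity, and the three-point forms have degree $O(|\bn|)$. So
\[
a_\bn(\bp)\prod_e\prod_{rs\le n_e}(p_e^2-p_{r,s}^2)
\]
is a polynomial of degree $O(\Lambda\log\Lambda)$. By \eqref{eq:bound}, it is at most $e^{C\Lambda\log^2\Lambda}$ on a fixed real set of positive measure. The Remez inequality gives a bound of the same form for $|\bp|\le C\sqrt\Lambda$. In that region the poles of $D$ have order $O(\sqrt\Lambda)$. At a fixed distance from $\frac16\Z$, Stirling's formula for $\Upsilon_b$ gives $|D|\le e^{C\Lambda\log\Lambda}$.

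Each value of $p_{r,s}$ occurs $O(\Lambda)$ times. For a suitable integer $k=O(\Lambda)$, the function
\[
g(\bp)=D(\bp)\,a_\bn(\bp)\,a_{\bn'}(\bp)\prod_e\sin^k(6\pi p_e)
\]
is therefore holomorphic on the polydisk. By the maximum principle, $\log|g|\le C\Lambda^{3/2}$ there. On the part of $\cK^d$ inside the polydisk, \eqref{eq:bound} gives $\log|g|\le C\Lambda$.

Run independent Brownian motions from the points $p_e^0$, each until it hits $\cK$ or reaches distance $\sqrt\Lambda$. The set $\cK$ is periodic and has positive measure. So the number of unit-size excursions from the real axis before hitting $\cK$ has geometric tails, and each excursion reaches distance $R$ with probability $O(1/R)$. The second alternative thus has probability $O(\Lambda^{-1/2})$. Since $\log|g|$ is subharmonic in each variable,
\[
\log|g(\bp^0)|\le C\Lambda+C\Lambda^{3/2}\Lambda^{-1/2}.
\]
The sines are bounded below on $\cU$, and the lemma follows.
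\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boot}]
The first assertion is in Proposition~\ref{prop:fact}. On $\cU$ we have $\Re\Delta(p)\ge|p|^2-C$. By Lemma~\ref{lem:complex}, for small $q$ the expanded right side of \eqref{eq:boot} converges absolutely and locally uniformly on $\cU^d$. Both sides are holomorphic there. By Proposition~\ref{prop:exp} and Lemma~\ref{lem:cD}, they agree almost everywhere on $\cK^d$. So they agree on $\cU^d$, which contains $([0,1]+i)^d$.
\end{proof}

\appendix
\section{Background on Bernoulli percolation}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:conv}]
This is the argument of \cite[Theorems 1.1 and 1.4, Remark 1.3]{Cam}. We recall it to show that it applies to diagrams. Replace each $z_i$ by the disk $B(z_i,\eps)$. That is, ask that no peripheral interface surround this disk, and that the other interfaces have diagram $\lambda$. The homotopy class of a curve that avoids the $z_i$ is stable under uniform convergence. So by \cite{CN} this probability converges as $\delta\to0$. The limit is conformally invariant, and by the domain Markov property it gives a martingale along the $\mathrm{SLE}_6$ from any leg. If $\infty\in\Omega$, the same holds by locality: we explore from the boundary until the component of $\infty$ contains no marked point.

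Suppose that each $z_i$ is joined to a small monochromatic circuit around it. Then the event in the lemma depends only on the configuration outside these circuits. Condition the lattice event and its $\eps$-version on their arms to a small distance $r$. By the coupling property, the two conditional probabilities differ by $O((\eps/r)^c)$, uniformly in $\delta$ and in the domain. Finally, $\pi_\delta^{-1}\P(z\leftrightarrow\partial B(z,r))$ tends to a constant times $r^{-2h}$ \cite{GPS}. So the limit in the lemma exists, and it is a locally uniform limit of the normalized $\eps$-probabilities. A conformal map $\varphi$ multiplies the small radii by $|\varphi'(z_i)|(1+o(1))$. Continuity, covariance and the martingale property follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:length}]
Around each marked point draw a disk $B_j$, whose radius is a quarter of the distance to the nearest other marked point. Take also a fixed disk around $\infty$. Cover the complement of the disks $\frac12B_j$ by $O(1+\log(1/r))$ disks $B$, such that each $2B$ avoids the $\frac14B_j$ and meets boundedly many of the others. Let $n_B$ be the number of crossings of $2B\setminus B$ by $\omega$.

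Cut the components of the diagram into pieces. First remove the arcs in each $B_j$ that enter $\frac12B_j$. Then cut the rest successively, following each curve from a point of some $B$ until it leaves $2B$. On $\cE$ this produces $O(1+\sum n_B)$ pieces. A simple chord of $B_j$ is homotopic to an arc of $\partial B_j$. A piece that ends at a leg can be unwound, and a piece in $2B$ is homotopic to a segment. Each piece thus accounts for boundedly many intersections with the rays, so
\[
L(\omega)\le C\Big(1+\sum_Bn_B\Big).
\]
The $n_B$ are independent of $\cA$, and each is independent of all but boundedly many of the others. They satisfy $\P(n_B\ge n)\le Ce^{-cn^2}$ by \cite{Aiz}. H\"older's inequality gives the first assertion.

For the second, place the components of the diagram at different heights. Each one is produced by at most one creation, the dragging of one leg along the component, and at most one annihilation. The number of legs stays bounded. The tangle is thus a product of $O(1+L(\omega))$ elementary tangles, taken from a finite list that depends only on the position of the $\gamma_e$ relative to the rays. In the stated ranges the $\gamma_e$ meet the rays boundedly many times, so only finitely many positions occur. Fixing bases for each of them gives the bound.
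\end{proof}

\end{document}
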